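\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\W{\mathbb{W}}
\def\G{\mathbb{G}}
\def\m{\mathfrak{m}}
\def\n{\mathfrak{n}}
\def\p{\mathfrak{p}}
\def\cR{\mathcal{R}}
\def\cH{\mathcal{H}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[The mod $2$ Moore space has no multiplicative exponent]{The iterated loop spaces of the mod $2$ Moore space have no multiplicative exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $n\geq4$, every power map $2^r$ on every iterated loop space of the mod $2$ Moore space $P^n(2)$ is essential. Thus the Barratt--Cohen conjecture fails for $P^n(2)$, whatever bound and whatever number of loops are allowed. We also prove that either the homotopy groups of $P^n(2)$ have no exponent, or Freyd's generating hypothesis is false.
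\end{abstract}

\maketitle

\section{Introduction}

This article concerns the exponent problem for the mod $2$ Moore space $P^n(2)=S^{n-1}\cup_2e^n$. A space has \emph{homotopy exponent} $p^r$ if $p^r$ annihilates the $p$-torsion in its homotopy groups. A loop space has \emph{multiplicative exponent} $p^r$ if its $p^r$-th power map is null homotopic. The second property is the usual route to the first.

We first recall what is known for the other Moore spaces. For odd $p$, the decompositions of Cohen, Moore and Neisendorfer~\cite{CMN,CMN3} led to Neisendorfer's theorem~\cite{N} that $\Omega^2P^n(p^r)$ has multiplicative exponent $p^{r+1}$. A single loop space of a Moore space never has a multiplicative exponent~\cite{CMN3}. Cohen, Mikhailov and Wu~\cite{CMW} showed that, for $p>3$, $n>1$ and $r>1$, the $p^{r+1}$-th power map of $\Omega P^{2n+1}(p^r)$ nevertheless becomes null after projection to the atomic factor containing the bottom cell. At the prime $2$, Theriault~\cite{T} obtained homotopy exponents for $P^n(2^r)$ when $r\geq2$.

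The remaining case is $P^n(2)$. Its identity map has order $4$. The conjecture of Barratt~\cite{Ba}, in the strong form which motivated the Cohen groups (see~\cite{HW} and \cite[Conjecture 7.4.7]{Y}), therefore predicts that $\Omega^2P^n(2)$ has multiplicative exponent $8$ for $n\geq4$. Cohen and Wu~\cite{CW} found homotopy classes of order $8$, and Mikhailov and Wu~\cite{MW} studied the power maps in the metastable range. One may ask, more modestly, whether some power map is null on some iterated loop space of $P^n(2)$. The answer is negative.

\begin{theorem}\label{theorem1.1}
Let $n\geq4$, $j\geq1$ and $r\geq0$. Then the power map
$$
2^r\colon\Omega^jP^n(2)\longrightarrow\Omega^jP^n(2)
$$
is essential. More precisely, there is a finite complex $K$ such that $[K,\Omega^jP^n(2)]$ contains an element of order greater than $2^r$.
\end{theorem}

So Neisendorfer's theorem has no analogue for $P^n(2)$, and no calculation with power maps, in the Cohen groups or elsewhere, can supply one.

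We do not show that $K$ can be taken to be a sphere, so the existence of a homotopy exponent is not decided unconditionally. We can, however, tie it to another old problem. Freyd's generating hypothesis~\cite{F} asserts that a map of finite spectra which induces zero on homotopy groups is null homotopic.

\begin{theorem}\label{theorem1.2}
Let $n\geq4$. If the generating hypothesis holds, then $\pi_*(P^n(2))$ contains elements of arbitrarily large order.
\end{theorem}

The proof runs as follows. The skeleta of Mahowald's Thom spectrum $Y$ over $\Omega S^2$ give retracts of $\Omega P^n(2)$. We study the $q$-th Goodwillie layer of these retracts, $q=2^h$, by Morava $E$-theory of large height $h$. Since $Sq^2$ is nonzero on $Y$, the stabilizer group acts on $E_*Y$ by translations. Near the point given by the $q$ elements of $\F_q$, it acts on $E_*(Y^{\wedge q})$ by permuting the factors transitively. After multiplication by enough one-dimensional cohomology classes, permutation modules with small stabilizers disappear. In this sense $Y^{\wedge q}$ becomes indistinguishable from a torsion free spectrum, in which no power of $2$ is zero.

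Several ingredients are adapted from earlier work. The use of free orbits of an elementary abelian group to force large orders is in the spirit of Browder~\cite{Br}. The filtration in Lemma~\ref{lemma2.1} is a variant of those of May and Ravenel~\cite{R}. Lemma~\ref{lemma4.2} is a stable version of an argument for endo-permutation modules; compare~\cite{BDEM} for Lie modules and~\cite{AB} for fixed points of partition complexes.

Section~\ref{section2} contains the group cohomology, and Section~\ref{section3} its geometric realization. Section~\ref{section4} treats the Goodwillie layers. Theorem~\ref{theorem1.1} is proved in Section~\ref{section5}, and Theorem~\ref{theorem1.2} in Section~\ref{section6}.

\section{Cohomology of the stabilizer groups}\label{section2}

Let $h\geq2$, $q=2^h$ and $\F=\F_q$. Let $A$ be the additive group of $\F$, and $\W$ the ring of Witt vectors. The automorphism group of the Honda formal group of height $h$ over $\F$ is $\G=S\rtimes T$, where $T=\F^\times$ and $S$ consists of the strict automorphisms. It acts on the Lubin--Tate ring $E_0=\W[[u_1,\dots,u_{h-1}]]$, whose maximal ideal is denoted by $\m$. Put $V=\m/(2,\m^2)$.

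Write $t_a(g)\in\F$ for the coefficients of $g\in S$, with $t_0=1$, and put $\bar g=t_1(g)$. The subgroups $S_a=\{t_1=\dots=t_{a-1}=0\}$ form a central series with quotients isomorphic to $A$. For $a<h$, the structure formulas of $BP_*BP$~\cite{R} give
\begin{equation}\label{equation2.1}
t_a(gg')=\sum_{l=0}^at_l(g)t_{a-l}(g')^{2^l},\qquad g(u_a)=\sum_{l=1}^au_l\,t_{a-l}(g)^{2^l}\ \text{ in }V.
\end{equation}
We call the characters of $T$ \emph{weights}, and index them by $\Z/(q-1)$ so that $t_a$ and $u_a$ have weight $2^a-1$. A \emph{root} is a weight of the form $2^x-2^{x'}$. Let $\chi$ be the character of weight $2^{h-1}$, so that $\chi(\zeta)=\sqrt\zeta$.

Form the pullback $\tilde S=S\times_A\W$ of $g\mapsto\bar g$ and the reduction $\W\to A$. The group $T$ acts on it, through Teichm\"uller lifts on $\W$. The projection $\tilde S\to\W$, followed by the $i$-th power of Frobenius, is a class $\theta_i\in H^1(\tilde S;\W)$ of weight $2^i$. All cohomology is continuous. Put
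$$
i_k=\lfloor h/(k+1)\rfloor,\qquad\alpha_s=2^{i_1}+\dots+2^{i_s}.
$$

\begin{lemma}\label{lemma2.1}
Fix $s\geq1$, $d\geq0$ and $j\in\Z$. For all large $h$:
\begin{enumerate}
\item $\theta_{i_1}\cdots\theta_{i_s}\neq0$ in $H^s(\tilde S;\F)$;
\item $\alpha_s$ is not a weight of $H^b(\tilde S;\Sym^dV\otimes\chi^j)$ for $b<s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\alpha_s$ is a sum of at most $n$ terms $\pm2^x$, $x\in\Z/h$, where $n+s<h$. Move the negative terms to the side of $\alpha_s$ and carry. Each carry reduces the number of terms, so no digit travels more than $n+s$ places. The two resulting cyclic binary expansions must agree. Hence every $i_k$ lies within $n+s$ of the exponent of a positive term; we say that this term is \emph{near} $i_k$. Below, $n$ is independent of $h$, while the distances between $0,i_1,\dots,i_s$ tend to infinity. So a root has its positive term near at most one $i_k$, and the terms contributed by $\chi^j$ are near none.

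The mod $2$ cohomology of each of $S_a/S_{a+1}$, $\W$ and $2\W$, with scalars extended to $\F$, is generated by classes of degree one whose weights are roots. By the Hochschild--Serre spectral sequence and passage to the limit, the weights of $H^b(S_2;\F)$ and $H^b(S_h\times2\W;\F)$ are sums of $b$ roots. In the spectral sequence of $S_2\to\tilde S\to\W$, the weight $\alpha_s$ therefore does not occur in total degree $s-1$. This proves (1).

The kernel of $\tilde S\to G=S/S_h$ is $S_h\times2\W$, and it acts trivially on $V$. The composition factors of its cohomology are characters of $T$. So (2) follows once we show that each weight of $H^b(G;\Sym^dV)$ is a sum of boundedly many terms, with positive terms near at most $b$ of the $i_k$.

Cut $[1,h)$ into consecutive intervals $I_0,\dots,I_s$, at the midpoints between consecutive members of $0,i_s,\dots,i_1$. Let $l_c$ be the least element of $I_c$. The functions on $G$ form the ring $\F[t_1,\dots,t_{h-1}]/(t_a^q-t_a)$. Give the cobar complex the increasing multiplicative filtration defined by
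$$
\deg t_a=4^a,\qquad\deg u_{l_c}=4^{h+1}c,\qquad\deg u_a=4^{h+1}c+2^{l_c}4^{a-l_c}\quad(l_c<a\in I_c).
$$
We have $4^l+2^l4^{a-l}<4^a$ for $0<l<a$. By \eqref{equation2.1}, the associated graded Hopf algebra is $\F[t_a]/(t_a^q)$ with the $t_a$ primitive. The graded coaction fixes $u_{l_c}$ and is given by
\begin{equation}\label{equation2.2}
u_a\longmapsto u_a+u_{l_c}\otimes t_{a-l_c}^{2^{l_c}}\qquad(l_c<a\in I_c).
\end{equation}
As a coalgebra, $\F[t_a]/(t_a^q)$ is the tensor product of the exterior coalgebras on the $t_a^{2^x}$, $0\leq x<h$, whose weights are the roots $2^{x+a}-2^x$. Let $\Gamma_c$ be the product of the factors with $a<|I_c|$ and $l_c\leq x\leq l_c+d$. For large $h$ these blocks are disjoint, and the polynomials of degree at most $d$ in the $u_a$, $a\in I_c$, form a $\Gamma_c$-comodule.

By the K\"unneth formula, the graded cohomology is a sum of tensor products with one factor for each $c$, and one for the remaining exterior coalgebras. By the Koszul resolution, a weight of the $c$-th factor in degree $b_c$ is a sum of $b_c$ roots from $\Gamma_c$ and at most $d$ weights $2^a-1$ with $a\in I_c$. Its positive terms are near at most one $i_k$. If $b_c=0$, then \eqref{equation2.2} shows that the only invariants are the powers of $u_{l_c}$, whose positive terms are near no $i_k$. The last factor contributes one root for each cohomological degree. This proves the claim.
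\end{proof}

From now on, all objects are regarded as sequences indexed by $h$. A tower $\{N_d\}$ of such sequences is \emph{pro-zero} if for each $d$ there is a $d'$, \emph{independent of $h$}, such that $N_{d'}\to N_d$ is zero. Pro-isomorphisms and exactness refer to the resulting abelian category of pro-objects.

For a sequence $N$ of discrete $\W[\tilde S]$-modules, put
$$
\cH^b(N)=\colim_s\Big(\prod_hH^{s+b}(\tilde S;N)\Big/\bigoplus_hH^{s+b}(\tilde S;N)\Big),
$$
where the maps are multiplication by $\theta_{i_{s+1}}$. If $T$ acts compatibly, let $\cH^b_0(N)$ be the natural summand obtained by taking weight $\alpha_s$ at the $s$-th stage. Both functors have long exact sequences. Lemma~\ref{lemma2.1} gives
\begin{equation}\label{equation2.3}
1\neq0\ \text{ in }\cH^0_0(\F),\qquad\cH^b_0(\Sym^dV\otimes\chi^j)=0\ \text{ for }b<0.
\end{equation}
Call a sequence, or a tower, of $\F[\tilde S]$-modules $N$ \emph{negligible} if $\cH^*(N\otimes N')$ is zero, or pro-zero, for every sequence $N'$ of discrete $\F[\tilde S]$-modules.

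We need the following modules. Let $P=\F[\xi_a:a\in A]$ and $\epsilon_a=\xi_a+\sqrt a$. Let $\G$ act on $P$ by
$$
g(\epsilon_a)=\epsilon_{a+\bar g}\quad(g\in S),\qquad\zeta(\epsilon_a)=\chi(\zeta)\epsilon_{a/\zeta}\quad(\zeta\in T).
$$
Let $P_d$ be the part of degree $d$ in the $\epsilon_a$. The derivation $\beta=\sum_a\partial/\partial\xi_a$ is an exact differential commuting with $S$. Put
$$
P'=\F[\xi_a^2]\ \subset\ Z=\ker\beta=\F[\xi_0^2,\ \xi_0+\xi_a],\qquad\text{so that }P=Z\oplus Z\xi_0.
$$
Let $P_*$ be $P$ with the twisted $S$-action $g*f=g(f+\sqrt{\bar g}\,\beta f)$. This is the action which agrees with the old one on $Z$ and sends $f\xi_0$ to $g(f)\xi_{\bar g}$ for $f\in Z$. It preserves the parity of the degree in the $\xi_a$.

Let $\mathfrak c$ be the set of even elements of $Z$ which vanish at $\epsilon=0$. Let $\hat Z,\hat P,\hat P_*$ be the towers of quotients by the powers of $\mathfrak c$, and let $\hat P'=\{P'/(\epsilon_a^2:a\in A)^d\}$. Modulo $\mathfrak cP$ we have $\epsilon_a^2=0$ and $\xi_0+\xi_a=\sqrt a\,(\xi_0+\xi_1)$. Hence $(\epsilon)^3\subset\mathfrak cP\subset(\epsilon)$. It follows that $\hat P'$, $\hat Z$ and $\hat P$ are pro-isomorphic to the towers of truncations by degree in the $\epsilon_a$.

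\begin{lemma}\label{lemma2.2}
\begin{enumerate}
\item For fixed $d>0$, the module $P_d$ is negligible, and so is its quotient by $P'\cap P_d$.
\item The map $\hat P'\to\hat P_*$ is pro-injective, with negligible cokernel.
\item The tower $\cH_0^b(\Sym^dV\otimes\chi^j\otimes\hat Z)$ is pro-zero for $b<0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Both are permutation modules on monomials, whose stabilizers $B\leq A$ have order at most $d$. On the preimage of $B$ in $\tilde S$, the reductions of the $\theta_i$ come from $\mathrm{Hom}(B,\F)$, which has dimension at most $\log_2d$. They are also pulled back from a subgroup of $\W$, whose cohomology is exterior. So any product of more than $\log_2d$ of them vanishes there. Now apply Shapiro's lemma.

(2) Pro-injectivity follows from the description by truncations, since $P_*=P$ as $Z$-modules. Both $\hat P/\hat P'$ and $\hat P_*/\hat P'$ are extensions of $\hat Z$ by $\hat Z/\hat P'$. The first is negligible by (1), so its connecting map
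$$
\partial\colon\cH^*(\hat Z\otimes N')\longrightarrow\cH^{*+1}(\hat Z/\hat P'\otimes N')
$$
is a pro-isomorphism. The connecting map of the second is $\partial+\theta_{h-1}\mathrm{pr}$, where $\mathrm{pr}$ is induced by the projection. Multiplication by $\theta_{h-1}$ commutes with $\partial$ and $\mathrm{pr}$ and has square zero. So this map is also a pro-isomorphism.

(3) For $c>0$ there are exact sequences $0\to Z_c\to P_c\to Z_{c-1}\otimes\chi\to0$, where $Z_c=Z\cap P_c$. By (1),
$$
\cH_0^b(\Sym^dV\otimes\chi^j\otimes Z_c)\cong\cH_0^{b-c}(\Sym^dV\otimes\chi^{j+c}),
$$
and this vanishes by \eqref{equation2.3}.
\end{proof}

\section{The geometric realization}\label{section3}

Let $E$ be Morava $E$-theory, with $E_*=E_0[u^{\pm1}]$ and $|u|=2$, and let $e$ be its connective cover. For a profinite group $\Gamma$ over $\G$, the results of \cite{GH,DH} provide a cosimplicial commutative ring spectrum $C(\Gamma^\bullet,E)$ realizing the continuous cobar complex. By a \emph{$\Gamma$-module} we mean a cartesian module over its connective cover. We write $U^{h\Gamma}$ for the totalization of such a module $U$.

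The terms of this cosimplicial ring are flat over $e$. So tensor products and Postnikov truncations of $\Gamma$-modules are computed on the underlying $e$-modules. If $N$ is a discrete semilinear module killed by a power of $\m$, then $\pi_{-b}(HN)^{h\Gamma}=H^b(\Gamma;N)$. A spectrum with an action of a finite quotient of $\Gamma$ gives a $\Gamma$-module by smashing with $e$ or $E$.

Since $\Z_2$ has cohomological dimension one, every continuous homomorphism $\tilde S\to\Z_2$ lifts to $\pi_{-1}e^{h\tilde S}$. This group is a $\W$-module, so $\theta_i$ lifts to an element of weight $2^i$. For a sequence $U$ of $\G$-modules, define $\cG_i(U)$ as we defined $\cH_0$, using the weight $\alpha_s$ part of $\pi_{i-s}U^{h\tilde S}$. Then $\cG_*$ takes cofibre sequences to long exact sequences, and $\cG_i(HN)=\cH_0^{-i}(N)$. A sequence of classes in $\pi_iU^{hS}$ defines an element of $\cG_i(U)$, by restriction and projection to weight $0$.

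Let $M$ be the mod $2$ Moore spectrum. Let $Y$ and $X=X(2)$ be the Thom spectra over $\Omega S^2$ and $\Omega S^3$ of \cite{Mah}. Then $Y$ is an $E_1$-ring in which $2=0$, and $X$ is an $E_2$-ring. Looping the Hopf map gives a map of $E_1$-rings $X\to Y$. On mod $2$ homology it is the inclusion $\F_2[x^2]\subset\F_2[x]$, where $|x|=1$, and $Y\simeq M\wedge X$.

We have $E_*X=E_*[z]$, where $z$ has degree $0$ and $uz$ is the usual generator of $BP_2X$. The $2$-cell of $X$ is attached by $\eta$. Hence, modulo $\m$, $g(z)=z+\bar g$ for $g\in S$ and $\zeta(z)=\zeta z$ for $\zeta\in T$. Index the factors of $q$-fold smash powers by $A$. Let $\G$ permute them by $g\cdot a=a+\bar g$ and $\zeta\cdot a=a/\zeta$. With the diagonal action, we obtain a map of $E_1$-algebras in $\G$-modules
$$
\cR=E\wedge X^{\wedge q}\longrightarrow\cR'=E\wedge Y^{\wedge q}.
$$

\begin{lemma}\label{lemma3.1}
We have $\pi_*\cR=E_*[z_a:a\in A]$. The ring $\pi_*\cR'$ is free over its central subring $E_*/2$, and $\pi_*(\cR'/2)$ is free of rank two over $\pi_*\cR'$. Modulo $\m$, the groups
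$$
\pi_i\cR,\qquad\pi_i\cR',\qquad\pi_i(\cR'/2)
$$
are $u^{i/2}$ times the parts of parity $i$ of $P'$, $Z$ and $P_*$ respectively. The first two identifications respect products and the $\G$-action, and the third respects the module structure and the $S$-action.
\end{lemma}
\begin{proof}
Choose $v\in\pi_1(Y/2)$ lifting $1\in\pi_0Y$, and let $v_a\in\pi_1(Y^{\wedge q}/2)$ be its image from the $a$-th factor. The difference $v_a-v_b$ lifts uniquely to a class $x_{ab}\in\pi_1(Y^{\wedge q})$. Its Hurewicz image is $x_a+x_b$. Since these are stable homotopy classes, $\G$ acts on their images in $E$-homology only by permuting the indices. The classes $1$ and $v_0$ are a basis of $\pi_*(\cR'/2)$ over $\pi_*\cR'$.

The spectrum $BP\wedge Y^{\wedge q}$ is a wedge of suspensions of $BP/2$. So $BP_*(Y^{\wedge q})$ is free over $BP_*/2$. Its quotient by the positive part of $BP_*$ is the integral homology ring, which is the kernel of the Bockstein on $\F_2[x_a]$. This ring is generated by the images of the $x_{ab}$ and the $uz_a$. Apart from linear relations, its defining relations are commutativity and $x_{ab}^2=uz_a+uz_b$. They have degree at most $4$. They therefore hold in $BP$-homology modulo the generator of $BP_2$, which maps into $\m E_*$. The identifications are now given by
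$$
z_a\mapsto\xi_a^2,\qquad x_{ab}\mapsto u^{1/2}(\xi_a+\xi_b),\qquad v_a\mapsto u^{1/2}\xi_a.\qedhere
$$
\end{proof}

Let $R$ and $R'$ be the connective covers of $\cR$ and $\cR'$. Evaluation at $\epsilon=0$ gives equivariant ring maps $R\to R'\to H\F$. Let $\n\subset\pi_0R$ and $\n'\subset\pi_0R'$ be the kernels. Let $I$ be the fibre of $R\to H\F$, and define
$$
R_d=\mathrm{cofibre}\,(I^{\otimes_Rd}\to R).
$$
Define $R'_d$ in the same way. Each is a $d$-fold extension of $H\F$-modules. For a module $N$ over $\pi_0R$ or $\pi_0R'$, write $\hat N$ for the tower of its quotients by the powers of $\n$ or $\n'$.

\begin{lemma}\label{lemma3.2}
For each $i$, the natural maps $\widehat{\pi_iR}\to\{\pi_iR_d\}$ and $\widehat{\pi_iR'}\to\{\pi_iR'_d\}$ are pro-isomorphisms. Moreover, for $N=\pi_iR'$ and fixed $w$, the tower $\widehat{N/\m^wN}$ has a filtration with quotients $\Sym^jV\otimes\widehat{N/\m N}$, $j<w$.
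\end{lemma}
\begin{proof}
We treat $R'$; for $R$, replace $E_0/2$ by $E_0$. Let $\Lambda=\pi_*R'$, let $\p$ be the kernel of $\Lambda\to\F$, and let $\bar\Lambda=\Lambda/\m\Lambda$. For a graded left $\Lambda$-module $N$, let $C_d(N)$ be the cone of $\p^{\otimes d}\otimes N\to N$, with derived tensor products over $\Lambda$. Then $H_0C_d(N)=N/\p^dN$. Call $N$ \emph{good} if $\{H_jC_d(N)\}_d$ is pro-zero for each $j>0$. Vector spaces over $\F$ are good, and extensions of good modules are good.

Suppose that $N=N^0\supset N^1\supset\cdots$, that each $N/N^w$ is good, and that $\{\Tor_j^\Lambda(\F,N^w)\}_w$ is pro-zero for each $j$. Then $N$ is good. Indeed, the right module $C_d(\Lambda)$ is built from sums of nonnegative shifts of $\F$, in a number of steps depending only on $d$. So $\{H_jC_d(N^w)\}_w$ is pro-zero, and $H_jC_d(N)\to H_jC_d(N/N^w)$ is injective for large $w$.

Recall that, over a regular local ring with maximal ideal $\mathfrak a$ and residue field $\F$, the maps $\Tor_j(\F,\mathfrak a^{w+1})\to\Tor_j(\F,\mathfrak a^w)$ are zero. The ring $\bar\Lambda$ is commutative. It is regular at $\p$, because after inverting $(\xi_0+\xi_1)^2$ it is a localized polynomial ring. The Koszul complex on $u_1,\dots,u_{h-1}$ shows that the homology of $\F\otimes^L_\Lambda\bar\Lambda$ consists of sums of copies of $\F$. So the criterion applies to $\p^w\bar\Lambda\subset\bar\Lambda$, and $\bar\Lambda$ is good. Hence $\Lambda/\m^w\Lambda$ is good, and the long exact sequences give the last assertion. By flatness, $\Tor^\Lambda(\F,\m^w\Lambda)=\Tor^{E_0/2}(\F,\m^wE_0/2)$. The criterion applies again, and $\Lambda$ is good.

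The Whitehead filtration gives a first quadrant spectral sequence from $H_*C_d(\Lambda)$ to $\pi_*R'_d$, natural in $d$. Therefore $\{\Lambda/\p^d\}\to\{\pi_*R'_d\}$ is a pro-isomorphism in each degree. Finally, $\n'\Lambda_i=\Lambda_i\n'$, since $\Lambda$ is commutative modulo $\m$. So the degree $i$ part of $\p^d$ lies between $\n'^d\Lambda_i$ and $\n'^{\,d-i}\Lambda_i$.
\end{proof}

Let $Q_d$ be the cofibre of $R_d\to R'_d$.

\begin{lemma}\label{lemma3.3}
Given $m$ and $d$, there is a $d'$ such that the image of
$$
\cG_1(\tau_{\leq m+1}Q_{d'})\longrightarrow\cG_1(\tau_{\leq m}Q_d)
$$
consists of multiples of $2$.
\end{lemma}
\begin{proof}
Consider the maps $\widehat{\pi_i(\cR/2)}\to\widehat{\pi_i(\cR'/2)}$ for $i\in\Z$, with cokernels $N_i$. We claim that they are pro-injective, that $\cH^*(N_i)$ is pro-zero, and that $\cH_0^b(\widehat{\pi_{-1}\cR'})$ is pro-zero for $b<0$. The $d$-th term of each tower is killed by $\m^d$, so it is enough to check this modulo each fixed $\m^w$. By Lemmas~\ref{lemma3.1} and~\ref{lemma3.2} and periodicity, we may then replace the towers by summands of $\Sym^jV$ tensored with $\hat P'$, $\hat P_*$ and $\chi^{\pm1}\otimes\hat Z$. The claim follows from Lemma~\ref{lemma2.2}.

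Multiplication by $2$ is pro-injective on $\widehat{\pi_iR}$ and zero on $\widehat{\pi_iR'}$. By Lemma~\ref{lemma3.2}, the tower $\{\pi_i(Q_d/2)\}$ is therefore $N_i$ for $i\geq1$. For $i=0$ it is the kernel of the surjection $N_0\to\widehat{\pi_{-1}\cR'}$. The group $\cH_0^{-1}$ of this kernel is $\cH_0^{-2}(\widehat{\pi_{-1}\cR'})$, which is pro-zero. By the Postnikov filtration, $\{\cG_1(\tau_{\leq m+1}(Q_d/2))\}_d$ is pro-zero. The map $\tau_{\leq m+1}Q_d\to(\tau_{\leq m}Q_d)/2$ factors through $\tau_{\leq m+1}(Q_d/2)$, and the assertion follows.
\end{proof}

\begin{prop}\label{proposition3.4}
Given $r$, there are $m$, $d>r$ and $h$ with the following property. If $x\in\pi_0(\tau_{\leq m}R_d)^{hS}$ maps to an odd integer in $B=\pi_0R/\n^{r+1}$, then $2^rx$ has nonzero image in $\pi_0(\tau_{\leq m}R'_d)^{hS}$.
\end{prop}
\begin{proof}
The module $\n/\n^2$ has a filtration with quotients $\F\cdot2$, $V$ and $\F[A]$, the last up to a character of $T$. So $B$ has a filtration, of length independent of $h$, with quotients $\Sym^iV\otimes P_j$ up to powers of $\chi$. Its bottom term is $\F\cdot2^r$. By \eqref{equation2.3} and Lemma~\ref{lemma2.2}(1), $\cH_0^{-1}$ vanishes on every quotient. Hence $\cH^0_0(\F)\to\cH^0_0(B)$ is injective, and $2^r\neq0$ in $\cG_0(HB)$.

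For $d>r$, the composite $Q_d\to\Sigma R_d\to\Sigma HB$ factors through $\tau_{\leq1}Q_d$. Apply Lemma~\ref{lemma3.3} a total of $r+1$ times. Since $2^{r+1}B=0$, we obtain $m\geq1$ and $d>r$ such that $\cG_1(\tau_{\leq m}Q_d)\to\cG_0(HB)$ is zero.

Suppose that for every $h$ there were a class $x$ contradicting the assertion. After multiplying by a $2$-adic unit, we may assume that $x$ maps to $1\in B$. Then $2^rx$ is a boundary from the cofibre of $\tau_{\leq m}R_d\to\tau_{\leq m}R'_d$, whose $m$-truncation is $\tau_{\leq m}Q_d$. Thus $2^r\in\cG_0(HB)$ lies in the image of $\cG_1(\tau_{\leq m}Q_d)$. This is a contradiction.
\end{proof}

\section{The Goodwillie layers}\label{section4}

Let $\ell\geq2$, and let $\rho$ be the permutation representation of $\Sigma_q$. Let $\Pi$ be the lattice of partitions of the set $A$. The $q$-th derivative $\partial_q$ of the identity functor is the Spanier--Whitehead dual of the double suspension of the proper part of $\Pi$~\cite{J,AM}. Put
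$$
\cL=\partial_q\wedge S^{\ell(\rho-1)},\qquad C=\Sigma^\infty\mathrm{Conf}_q(\mathbb R^\ell)_+.
$$
The spectrum $\cL$ is a wedge of $(q-1)!$ spheres of dimension $(\ell-1)(q-1)$. For a spectrum $U$, put
$$
\cD(U)=(\cL\wedge U^{\wedge q})_{h\Sigma_q},\qquad\cC(U)=(C\wedge U^{\wedge q})_{h\Sigma_q}.
$$
The $q$-th Goodwillie layer of $F=\Omega^\ell\Sigma^\ell$ is $\Omega^\infty\cD$. The James--Hopf map $F(U)\to\Omega^\infty\cC(U)$ of \cite{CMT} is natural in connected spaces $U$, and its target is $q$-homogeneous. So it factors through the Taylor approximation $P_qF$. By the classification of homogeneous functors~\cite{G}, its restriction to the layer is induced by a $\Sigma_q$-map $\kappa\colon\cL\to C$. Write $\kappa_U\colon\cD(U)\to\cC(U)$ for the induced map.

\begin{lemma}\label{lemma4.1}
The cofibre of $\kappa$ is a finite spectrum with cells in dimensions at most $(\ell-1)(q-2)$.
\end{lemma}
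\begin{proof}
By \cite{C}, the homology of $C$ is free and is concentrated in degrees divisible by $\ell-1$. Its top group has degree $(\ell-1)(q-1)$ and rank $(q-1)!$, and it is spanned by iterated Browder brackets. Evaluate $F$ on a wedge of $q$ spheres. The brackets are the Hurewicz images of the multilinear Whitehead products~\cite{C}. These products lift to the $q$-th cross effect of $F$, which maps to the $q$-th cross effect of the layer. So $\kappa$ is onto the top homology group, and it is an isomorphism there because the ranks agree.
\end{proof}

\begin{lemma}\label{lemma4.2}
There is an $A$-equivariant map $\lambda\colon D\cL\wedge\cL\to S^0$ which sends the identity of $\cL$ to an odd integer.
\end{lemma}
\begin{proof}
For each $B\leq A$, the proper part of the fixed lattice $\Pi^B$ is a wedge of spheres of a single dimension. For $B=1$ this is classical. For $B=A$ we have the Tits building, which is a nonempty wedge. Otherwise, consider the complements in $\Pi^B$ of the partition into $B$-cosets. They are the partitions whose blocks are the $B$-translates of a transversal, so they form an antichain. The interval below such a complement is the partition lattice of $A/B$, and the interval above it is the subgroup lattice of $B$. The Bj\"orner--Walker complementation formula~\cite{BW} gives the claim.

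Regard $\partial_q$ as a finite genuine $A$-spectrum. All geometric fixed points of $D\partial_q\wedge\partial_q$ are then wedges of $0$-spheres. By isotropy separation, the fibre of
$$
(D\partial_q\wedge\partial_q)^A\longrightarrow\Phi^A(D\partial_q\wedge\partial_q)
$$
is connective. Hence there is an $A$-map $\varphi\colon\partial_q\to\partial_q$ such that $\Phi^A\varphi$ is the projection onto one sphere. Its trace is an element of the Burnside ring with mark $1$ at $A$. Since $A$ is a $2$-group, its mark at the trivial subgroup is odd. Take $\lambda(f)=\tr(\varphi f)$.
\end{proof}

\begin{theorem}\label{theorem4.3}
Given $r$, there is a $q$ such that $2^r\kappa_{\Sigma^NY}\neq0$ for all large $\ell$ and all integers $N$.
\end{theorem}
\begin{proof}
Choose $m,d,h$ as in Proposition~\ref{proposition3.4}, and let $\ell>m$. Suppose that $2^r\kappa_{\Sigma^NY}=0$.

For a $\Sigma_q$-spectrum $U$, the projection and the transfer are natural equivariant maps $U\to U_{h\Sigma_q}\to U$. The underlying map of their composite is $\sum_\sigma\sigma$. For $U=\cL\wedge S^{N\rho}\wedge Y^{\wedge q}$, this composite followed by $\kappa\wedge1$ is killed by $2^r$. Cancel $S^{N\rho}$, restrict to $X^{\wedge q}$, take the adjoint and smash with $E$. We obtain maps of $S$-modules
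$$
\cR\xrightarrow{\ \nu\ }D\cL\wedge\cL\wedge\cR\longrightarrow D\cL\wedge C\wedge\cR'
$$
whose composite is killed by $2^r$. On homotopy groups, $\nu(y)=\sum_\sigma\pm\sigma\otimes\sigma y$, with sign $+$ for $\sigma=1$.

The cells of $D\cL\wedge C$ have dimension at most $0$. So $D\cL\wedge C\wedge\tau_{<0}\cR'$ has no homotopy in nonnegative degrees, and the composite is still killed by $2^r$ when $\cR,\cR'$ are replaced by $R,R'$. Now map $R'$ to $\tau_{\leq m}R'_d$. By Lemma~\ref{lemma4.1}, the cofibre of
$$
D\cL\wedge\cL\wedge\tau_{\leq m}R'_d\longrightarrow D\cL\wedge C\wedge\tau_{\leq m}R'_d
$$
has no homotopy in positive degrees. So this map is injective on homotopy classes of maps from $R$. Applying $\lambda$, we get a map of $S$-modules
$$
f\colon R\longrightarrow\tau_{\leq m}R_d,\qquad f_*(y)=\sum_\sigma c_\sigma\,\sigma y,
$$
with $c_\sigma\in\Z$ and $c_1$ odd, such that $2^rf$ becomes null in $\tau_{\leq m}R'_d$.

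Let $I_e$ be the fibre of $e\to H\F$, and let $e_c$ be the cofibre of $I_e^{\otimes c}\to e$. This is a commutative algebra, being a partial totalization of the Amitsur complex~\cite{MNN}, and $\pi_0e_c=E_0/\m^c$. For an $H\F$-module $U$, the map $I_e\otimes U\to U$ is null. By d\'evissage, $\colim_c[e_c\otimes R,U]=[R,U]$ whenever $U$ has finitely many homotopy groups, each killed by a power of $\m$. Thus, for large $c$, the map $f$ factors through a map
$$
\bar f\colon\tau_{\leq m}(e_c\otimes R)\longrightarrow\tau_{\leq m}R_d
$$
such that $2^r\bar f$ becomes null in $\tau_{\leq m}R'_d$.

Let $[a]\in\W$ be the Teichm\"uller lift of $a$, and consider
$$
\delta=\prod_{a\in A}\big(1-(z_a-[a])^{q-1}\big)\in\pi_0R.
$$
It is $S$-invariant modulo $\m$. Modulo $\n$, we have $\delta\equiv1$ and $\sigma\delta\equiv0$ for $\sigma\neq1$. Since $2\in\m\subset\n$, a high power $\delta^{2^t}$ is invariant modulo $\m^c$ and satisfies the same congruences modulo $\n^{r+1}$.

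The $E_2$-ring $\tau_{\leq m}(e_c\otimes R)$ has finitely many homotopy groups, all killed by $2^c$. By the Leibniz rule in its descent spectral sequence, a higher power $\delta^{2^t}$ lifts to its $S$-homotopy fixed points. Let $x$ be the image of this lift under $\bar f$. Then $x$ maps to $c_1$ in $B$, while $2^rx$ maps to zero in $\pi_0(\tau_{\leq m}R'_d)^{hS}$. This contradicts Proposition~\ref{proposition3.4}.
\end{proof}

\section{Applications to the Moore spaces}\label{section5}

Let $Y_v$ be the $v$-skeleton of $Y$, with one cell in each dimension from $0$ to $v$. Its suspensions in the stable range are regarded as spaces.

\begin{lemma}\label{lemma5.1}
Let $b\geq2$, $w\geq1$ and $v=2^w+1$. Then $\Omega\Sigma^{vb+2}Y_{v-2}$ is a homotopy retract of $\Omega P^{b+2}(2)$. In particular, so is $\Omega P^{3b+3}(2)$.
\end{lemma}
\begin{proof}
Let $U$ be a $2$-local suspension and $v$ an odd integer. The Dynkin--Specht--Wever idempotent splits off a retract $L_v(U)$ of $U^{\wedge v}$, whose homology is the $v$-th Lie power of $\tilde H_*(U;\F_2)$. Wu~\cite{W} proved that $\Omega\Sigma L_v(U)$ is a homotopy retract of $\Omega\Sigma U$. Take $U=\Sigma^bM$. Then $L_v(U)$ is in the stable range, so it suffices to show that $\Sigma Y_{v-2}$ is a stable retract of $L_v(M)$.

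Let $H=H_*(M;\F_2)$, with basis $x_0,x_1$, regarded as the standard representation of the algebraic group $GL_2$. The duality pairing $M\wedge M\to S^1$ on the first two factors, and the product of $Y$ on the others, give a map $\mu\colon M^{\wedge v}\to\Sigma Y_{v-2}$. On homology it is the natural map $H^{\otimes v}\to\det\otimes\Sym^{v-2}H$.

The Lie power $L_v(H)$ is a summand of $H^{\otimes v}$, so it is a tilting module~\cite{Do}. Its highest weight space is spanned by
$$
\mathrm{ad}(x_0)^{2^w}(x_1)=x_0^{2^w}x_1+x_1x_0^{2^w}.
$$
The indecomposable tilting module with this highest weight is the Steinberg module $\det\otimes\Sym^{2^w-1}H$, which is simple. It is therefore a summand of $L_v(H)$. The map $\mu_*$ is nonzero on the displayed vector, so it is an isomorphism on this summand.

By Schur--Weyl duality~\cite{DP}, the projection of $H^{\otimes v}$ onto the summand is induced by an element of $\Z[\Sigma_v]$. The telescope of the corresponding self-map is a retract $U'$ of $M^{\wedge v}$. The composite $U'\to L_v(M)\to M^{\wedge v}\to\Sigma Y_{v-2}$ is a homology isomorphism, and the assertion follows. The last statement is the case $w=1$.
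\end{proof}

We use two standard facts to pass from spectra to spaces.

The first is James periodicity. Fix a finite spectrum $K$ and a lower bound on connectivity. Then there is a $c$ such that, for $N\geq0$ divisible by $2^c$, there are isomorphisms
\begin{equation}\label{equation5.1}
[K,U_{h\Sigma_q}]\cong[\Sigma^{Nq}K,(S^{N\rho}\wedge U)_{h\Sigma_q}],
\end{equation}
natural in the $2$-local $\Sigma_q$-spectra $U$ satisfying that bound. Indeed, both sides depend only on a fixed finite skeleton of $B\Sigma_q$. Over this skeleton the spherical fibration of $N\rho$ is $2$-locally trivial.

The second is the following.

\begin{lemma}\label{lemma5.2}
Let $U$ be a $c$-connected space, $c\geq1$, and let $K$ be a finite suspension of dimension less than $(q+1)c$. Suppose that $f\colon\Sigma^\infty K\to\cD(U)$ satisfies $2^r\kappa_Uf\neq0$. Then $[K,\Omega^\ell\Sigma^\ell U]$ is not annihilated by $2^r$.
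\end{lemma}
\begin{proof}
The map $F(U)\to P_qF(U)$ is $(q+1)c$-connected, by the convergence of the Goodwillie tower~\cite{G,J}. So the adjoint $K\to\Omega^\infty\cD(U)\to P_qF(U)$ lifts to $F(U)$. The James--Hopf map induces a homomorphism on $[K,-]$, and it sends this lift to $\kappa_Uf$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem1.1}]
Put $b=n-2$. Choose $q$ and $\ell\geq\max(j,2)$ as in Theorem~\ref{theorem4.3}, and put $N_0=b+2-\ell$. The homotopy groups of $\cC(\Sigma^{N_0}Y)$ are finite, so there are no nonzero phantom maps into it. Hence there are a finite spectrum $K$ and a map $f\colon K\to\cD(\Sigma^{N_0}Y)$ with $2^r\kappa f\neq0$. The map $f$ factors through $\cD(\Sigma^{N_0}Y_{v-2})$ for all large $v$.

Take $v=2^w+1$ with $w$ large, and put
$$
N=vb+2-\ell=N_0+2^wb,\qquad U=\Sigma^NY_{v-2}.
$$
By \eqref{equation5.1}, there is a map
\begin{equation}\label{equation5.2}
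f'\colon K'=\Sigma^{(N-N_0)q}K\longrightarrow\cD(U)\qquad\text{with }2^r\kappa_Uf'\neq0.
\end{equation}
The dimension of $K'$ is $Nq$ plus a constant independent of $w$, and $U$ is $(N-1)$-connected. For large $w$, the spectrum $K'$ comes from a finite suspension, and Lemma~\ref{lemma5.2} applies. So the finite $2$-group $[K',\Omega^\ell\Sigma^\ell U]$ has an element of order greater than $2^r$.

Since $\Sigma^\ell U=\Sigma^{vb+2}Y_{v-2}$ and $\ell\geq2$, Lemma~\ref{lemma5.1} embeds this group in
$$
[K',\Omega^\ell P^n(2)]=[\Sigma^{\ell-j}K',\Omega^jP^n(2)].
$$
This completes the proof.
\end{proof}

\section{Applications to the generating hypothesis}\label{section6}

Theorem~\ref{theorem1.2} is a consequence of the following statement.

\begin{theorem}\label{theorem6.1}
Let $n\geq4$, and suppose that $2^t\cdot\pi_*(P^n(2))=0$ for some $t$. Then there are maps between finite spectra, of arbitrarily large order, which induce zero on homotopy groups.
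\end{theorem}
\begin{proof}
Let $r>t$, and keep the notation of \eqref{equation5.2}, with $w$ now fixed. The spectra $K'$ and $\cC(U)$ are finite, and the map $2^t\kappa_Uf'$ between them has order greater than $2^{r-t}$. We claim that it induces zero on homotopy groups.

If not, there is a class $y\in\pi_k\cD(U)$ with $2^t\kappa_U(y)\neq0$. Let $2^c$ be the period in \eqref{equation5.1} for the sphere $S^k$. Put $b_0=b$ and $b_{i+1}=3b_i+1$. The map $b\mapsto3b+1$ permutes $\Z/2^c$, so $b_i\equiv b\pmod{2^c}$ for infinitely many $i$. For such $i$, put $U_i=\Sigma^{v(b_i-b)}U$. Then \eqref{equation5.1} gives a class $y_i\in\pi_*\cD(U_i)$, of degree $k+v(b_i-b)q$, with $2^t\kappa(y_i)\neq0$.

For large $i$, Lemma~\ref{lemma5.2} shows that $2^t$ does not annihilate the homotopy groups of $\Sigma^\ell U_i=\Sigma^{vb_i+2}Y_{v-2}$. By repeated use of Lemma~\ref{lemma5.1}, these groups are summands of $\pi_*(P^{b_i+2}(2))$, and hence of $\pi_*(P^n(2))$. This contradicts the hypothesis.
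\end{proof}

\end{document}
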